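\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{thm}[conj]{Theorem}
\newtheorem{lem}[conj]{Lemma}
\newtheorem{rem}[conj]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newenvironment{pf}[1][Proof]{\par\medskip\noindent{\bf #1:}\ }{\hfill$\square$\par\medskip}

\begin{document}
\title{\Large On the number of points in Tverberg's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Tverberg--Vre\'cica conjecture predicts that any $k+1$ sets of
$(r_i-1)(n+1)+1$ points in $\R^{n+k}$ can be split, the $i$-th one into $r_i$
parts, so that one $k$-flat meets the convex hulls of all the parts. We
determine, to within three points, how many additional points are needed in each
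set. The statement is true with $n-1$ additional points, and for $n\geq5$ it is
false with $n-5$ of them.

The conjecture is known to hold when all $r_i$ are powers of one prime $p$ and
$pn$ is even. We show that, for arbitrary $k$ and large $n$, both conditions are
necessary. The upper bound uses characteristic classes. The lower bound comes
from the reduction modulo $p$ of an arrangement of complex hyperplanes.
\end{abstract}

\section{Introduction}

Rado's centerpoint theorem and the Ham sandwich theorem are the two extreme cases
of the center transversal theorem of \v Zivaljevi\'c and Vre\'cica \cite{zv} and
Dol'nikov \cite{do}.

\begin{thm}
\label{ZV}
For any $k+1$ probability measures on $\R^d$, $0\leq k<d$, some $k$-flat lies only
in closed halfspaces carrying at least $\frac1{d-k+1}$ of each measure.
\end{thm}

For $k=0$ this has a combinatorial explanation, found by Tverberg \cite{t}.

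\begin{thm}
\label{T}
Any $(r-1)(d+1)+1$ points of $\R^d$ admit a partition into $r$ parts whose convex
hulls have a common point.
\end{thm}

Call a flat an {\em $r$-transversal} of a finite set $S$ if it meets the convex
hulls of $r$ pairwise disjoint subsets of $S$. Throughout the paper $n=d-k\geq1$
is the codimension of the flats. In 1989 Tverberg proposed the following extension
of Theorem \ref{T}, which would explain Theorem \ref{ZV} for every $k$. It was
published in \cite{tv}.

\begin{conj}
\label{Tc}
If $S_0,\dots,S_k\subset\R^{n+k}$ and $|S_i|=(r_i-1)(n+1)+1$, then some $k$-flat
is an $r_i$-transversal of $S_i$ for every $i$.
\end{conj}

In the {\em continuous version}, $S_i$ is replaced by a continuous mapping of a
simplex with $|S_i|$ vertices, and the flat has to meet the images of $r_i$
pairwise disjoint faces.

Tverberg and Vre\'cica \cite{tv} settled the case $n=1$ and some cases with
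$k=1$. For $n=2$ they showed that $3r_i$ points suffice. The continuous version
was proved by \v Zivaljevi\'c \cite{z} when all $r_i$ are equal to an odd prime
and $d,k$ are odd, and by Vre\'cica \cite{v} when all $r_i$ are equal to $2$. Both
results are contained in the following theorem of Karasev \cite{k}.

\begin{thm}
\label{K}
If all $r_i$ are powers of one prime $p$ and $pn$ is even, then Conjecture
\ref{Tc} holds, also in the continuous version.
\end{thm}

Colored and complex analogues are given in \cite{bmz} and \cite{ss}, and the
remaining cases of Conjecture \ref{Tc} are recorded as open in \cite{ss}; see also
\cite{bs}. The continuous version fails in general already for $k=0$, when $r_0$
is not a prime power \cite{oz,mw,f}, but these examples are not linear. For
arbitrary $r_i$ one can round up to a power of $2$ and apply Theorem \ref{K}. This
may require twice the conjectured number of points.

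Let $e(n)$ be the least number of points which have to be added to each $S_i$ in
order to make Conjecture \ref{Tc} true in codimension $n$, for all $k$ and all
$r_i$. The main result of this paper is that
$$n-4\leq e(n)\leq n-1 .$$
So the conjecture is false, and the correct size of the sets is $r_i(n+1)$ up to
an absolute constant. We also prove a converse of Theorem \ref{K}.

As in \cite{v}, the upper bound is reduced to a statement about a Stiefel--Whitney
class. For the lower bound we show, by \'etale cohomology, that the obstruction
attached to a set with $r$ parts is annihilated by a power of any prime dividing
$r$. Two different primes therefore remove the obstruction. We then turn the
resulting continuous sections into finite sets of points.

\section{The result}

Our main goal is the following theorem. Since $(r_i-1)(n+1)+1=r_i(n+1)-n$, it
gives the stated bounds on $e(n)$.

\begin{thm}
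\label{linear}
{\rm (i)} If $S_0,\dots,S_k\subset\R^{n+k}$ are finite sets with
$|S_i|\geq r_i(n+1)-1$, then some $k$-flat is an $r_i$-transversal of $S_i$ for
every $i$.

{\rm (ii)} For every $n\geq5$ there are $k$, numbers $r_i\geq2$ and sets
$S_0,\dots,S_k\subset\R^{n+k}$ with $|S_i|=r_i(n+1)-5$, for which no such flat
exists.
\end{thm}

With the original number of points we obtain an exact criterion.

\begin{thm}
\label{class}
Let $\mathcal R$ be a nonempty finite set of integers $\geq2$, and let
$n\geq\max\mathcal R+2$. Conjecture \ref{Tc} holds in codimension $n$ for all $k$
and all $r_0,\dots,r_k\in\mathcal R$ if and only if $\mathcal R$ consists of
powers of one prime $p$ and $pn$ is even. The same is true for the continuous
version.
\end{thm}

In particular, for $r_0=\dots=r_k=r\geq2$ and $n\geq r+2$, the conjecture holds
for all $k$ exactly when $r$ is a prime power and $rn$ is even.

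We derive these theorems from two more general statements. The first one allows
continuous and linear mappings together, so it contains both Theorem
\ref{linear}(i) and the main theorem of \cite{v}.

\begin{thm}
\label{upper}
For $0\leq i\leq k$, let $\varphi_i:\Delta_i\to\R^{n+k}$ be a continuous mapping
of a simplex with $N_i$ vertices. Suppose that for each $i$ one of the following
holds:

{\rm (a)} $r_i$ is a power of $2$ and $N_i\geq(r_i-1)(n+1)+1$;

{\rm (b)} $\varphi_i$ is affine and $N_i\geq r_i(n+1)-1$.

\noindent Then some $k$-flat meets, for every $i$, the images of $r_i$ pairwise
disjoint faces of $\Delta_i$.
\end{thm}

\begin{thm}
\label{lower}
Let $n\geq3$ and $r,r',\rho\geq2$. Suppose that one of the following holds:

{\rm (A)} there are two different primes $p\mid r$ and $p'\mid r'$;

{\rm (B)} $n$ is odd and $r$ has an odd prime divisor $p$.

\noindent Put $r_0=r$, $r_1=r'$ and $r_i=\rho$ for $i\geq2$. Then for some $k$
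there are sets $S_0,\dots,S_k\subset\R^{n+k}$ with
$$|S_0|=rn-2,\qquad |S_1|=r'n-2,\qquad |S_i|=(\rho-1)(n+2)\quad(i\geq2),$$
such that no $k$-flat is an $r_i$-transversal of $S_i$ for every $i$.
\end{thm}

A counterexample remains one when points are deleted. So Theorem \ref{linear}(ii)
follows from the case $r=3$, $r'=2$, $\rho=n$ of Theorem \ref{lower}, in which the
sizes are $3(n+1)-5$, $2(n+1)-4$ and $n(n+1)-2$.

The ``if'' part of Theorem \ref{class} is Theorem \ref{K}. If its condition fails,
then some $r,r'\in\mathcal R$, possibly equal, satisfy (A) or (B), and we take any
$\rho\in\mathcal R$. The sets of Theorem \ref{lower} then have at least the
conjectured size, because $rn-2\geq(r-1)(n+1)+1$ for $n\geq r+2$. It remains to
prove Theorems \ref{upper} and \ref{lower}.

We write $[N]=\{1,\dots,N\}$. The Grassmann manifold of $n$-dimensional subspaces
$L\subset\R^m$ is denoted by $\Gr_{m,n}$, its canonical bundle by $\xi$, and the
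orthogonal projection onto $L$ by $\pi_L$. For a sequence $X=(x_1,\dots,x_N)$ of
vectors, $\nu(X)$ is the largest number of pairwise disjoint sets $P\subset[N]$
with $0\in\conv\{x_i:i\in P\}$. We shall use twice the following fact. If
$v_1,\dots,v_q\in\R^{n+q}$ are linearly independent, then the section
\begin{equation}
\label{sec}
L\mapsto(\pi_Lv_1,\dots,\pi_Lv_q)
\end{equation}
of $\xi^{\oplus q}$ over $\Gr_{n+q,n}$ has exactly one zero, and this zero is
nondegenerate.

\begin{pf}[Proof of Theorem \ref{upper}]
Regard $\R^d$, $d=n+k$, as the hyperplane $\R^d\times\{1\}$ of $\R^{d+1}$. Let
$O_i\subset\Gr_{d+1,n}$ be the open set of those $L$ for which $L^\perp$ does not
meet the images of $r_i$ pairwise disjoint faces of $\Delta_i$. If $L$ lies in no
$O_i$, then $L^\perp\cap\R^d$ is the required flat. By (\ref{sec}) we have
$w_n(\xi)^{k+1}\neq0$, so $k+1$ open sets on which $w_n(\xi)$ vanishes cannot
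cover $\Gr_{d+1,n}$. It therefore suffices to show that $w_n(\xi)$ vanishes on
each $O_i$.

We fix $i$ and drop it from the notation. Passing to a face, we may assume that
$N$ is equal to the bound in (a) or (b). All homology in this proof has
coefficients $\F_2$. Every such homology class is represented by a closed manifold
\cite{th}. So let $g:B\to O$ be a mapping of a closed connected smooth
$n$-manifold, and write $\xi$ for $g^*\xi$. We have to show that $w_n(\xi)=0$.

Let $K=[r]^{*N}$ be the deleted join of the simplex. It is $(N-2)$-connected and
has dimension $N-1$. Its vertices are the pairs $(i,j)\in[N]\times[r]$, and its
points are the nonnegative matrices $y=(y_{ij})$ with total sum $1$ and at most
one nonzero entry in each row. Let $t_j$ be the sum of the $j$-th column
$y_{\cdot j}$, and put
$$f_j(b,y)=t_j\,\pi_{g(b)}\varphi(y_{\cdot j}/t_j)\in\xi_b ,$$
with $f_j=0$ if $t_j=0$. Let $W\subset\R^r$ be the subspace of vectors with zero
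sum, and let $\eta=(\xi\oplus\R)\otimes W$, a bundle of rank $D=(r-1)(n+1)$. As in
\cite{sa}, let $\Phi(b,y)$ be the orthogonal projection of
$((f_j,t_j))_{j\in[r]}$ to $\eta_b$. Put
$$\Theta(b,y)=\big(\Phi(b,y),\,f_1+\dots+f_r\big)\in\eta_b\oplus\xi_b .$$
A zero of $\Theta$ would have $t_j=1/r$ and $f_j=0$ for all $j$. Since
$g(b)\in O$, there are no zeros.

\smallskip
{\em Case} (a). Here $N=D+1$, and the argument is that of \cite{k}. Identify $[r]$
with an elementary abelian $2$-group $G$. It acts freely on $K$, and $W$ is the sum
of its nontrivial characters $\chi$. The mapping $\Theta$ gives a nowhere zero
section of a bundle over $B\times K/G$. Since $\dim B=n$, the top Stiefel--Whitney
class of this bundle is $w_n(\xi)\times\prod_{\chi\neq1}w_1(\chi)^{n+1}$. The
second factor is nonzero in the polynomial ring $H^*(BG)$. It remains nonzero in
$H^D(K/G)$, because $K$ is $(D-1)$-connected. Hence $w_n(\xi)=0$.

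\smallskip
{\em Case} (b). Here $N=D+n$, and by case (a) we may assume $r\geq2$. We have
$f_j=\sum_iy_{ij}x_i(b)$, where $x_1,\dots,x_N$ are sections of $\xi$ with
$\nu(x_1(b),\dots,x_N(b))<r$ for all $b$. Let $E_0$ be the complement of the zero
section in $\eta\oplus\xi$. Let $\Sigma\subset E_0$ be the unit sphere bundle of
$\eta$, a closed manifold of dimension $N-1$. Suppose that $w_n(\xi)\neq0$.

\smallskip
{\em Step 1. The class $[\Sigma]\in H_{N-1}(E_0)$ is nonzero.}
A smooth section $s''$ of $\xi$ which is transversal to the zero section has an odd
number of zeros. Choose a smooth section $s'$ of $\eta$ which vanishes at none of
them. The positive multiples of $(s',s'')$ form a properly embedded submanifold of
$E_0$, and it meets $\Sigma$ transversally in an odd number of points.

\smallskip
{\em Step 2. For some $b_0$ the mapping $\Theta(b_0,\cdot):K\to E_0$ is
null-homotopic.}
Since $w_n(\xi)\neq0$, the section $x_1$ has a zero $b_0$. At this point
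$\nu(x_2,\dots,x_N)\leq r-2$. So $\nu(x_1,\dots,x_N)<r$ for every value of $x_1$,
and after a homotopy we may assume that $x_1=u\neq0$. We claim that no $y\in K$
satisfies
$$t_1=\dots=t_r=1/r,\qquad f_1=su,\qquad f_2=\dots=f_r=0$$
with $s>0$. Indeed, if $y_{1j}=0$ for all $j\geq2$, then the columns $2,\dots,r$
show that $\nu(x_2,\dots,x_N)\geq r-1$. If, say, $y_{12}>0$, then
$$\sum_{i\geq2}(y_{12}y_{i1}+sy_{i2})\,x_i=y_{12}su-sy_{12}u=0 .$$
This nontrivial relation and the columns $3,\dots,r$ give the same contradiction.
Now $\Theta$ is an injective affine function of $((f_j,t_j))_j$ on the hyperplane
$\sum t_j=1$. So the claim says that the image of $K$ misses a ray issuing from
the origin of the fiber, and the complement of such a ray is contractible.

\smallskip
{\em Step 3. Up to homotopy, the inclusion $\Sigma\subset E_0$ factors through
$\Theta:B\times K\to E_0$.}
This is a parametrized form of an argument of Avvakumov and Karasev \cite{ak}. Let
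$0<\varepsilon<\min|\Theta|$. Take the barycentric subdivision of a fine
triangulation of $\Sigma$, and give the color $i\in[N]$ to the barycenters of the
$(i-1)$-dimensional simplices. We have $\sum_j\Phi(b,(i,j))=0$. So we can send each
vertex $(b,u)$ of color $i$ to a vertex $(i,j)$ of $K$ with
$\langle u,\Phi(b,(i,j))\rangle\geq0$. The vertices of a simplex have different
colors, so this defines a simplicial mapping $\sigma:\Sigma\to K$. Since
$\Phi(b,\cdot)$ is affine on the faces of $K$, for a sufficiently fine
triangulation
$$\langle u,\Phi(b,\sigma(b,u))\rangle>-\varepsilon
\qquad\mbox{for all }(b,u)\in\Sigma .$$
Thus $\Theta(b,\sigma(b,u))$ is never a negative multiple of $(u,0)$, and the
linear homotopy between these two vectors stays in $E_0$.

\smallskip
As $N-1>n$, the K\"unneth formula gives
$H_{N-1}(B\times K)=H_{N-1}(\{b_0\}\times K)$. So Steps 2 and 3 imply
$[\Sigma]=0$, which contradicts Step 1.
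\end{pf}

The proof of Theorem \ref{lower} needs four lemmas. The first one concerns complex
measures on a finite set for which no subset has measure $1/r$. Let $M\geq2$, write
$\mu(I)=\sum_{a\in I}\mu_a$, and put
$$A=\{\mu\in\C^M:\mu([M])=1\},\qquad
Y=\{\mu\in A: r\mu(I)\neq1\mbox{ for all }I\subset[M]\}.$$
Let $\partial A$ and $\partial Y$ be the subsets where $\mu_1\cdots\mu_M=0$. Let
$\Delta\subset A$ be the standard real simplex, and define $\lambda:A\to\Delta$ by
$$\lambda_a(\mu)=|\mu_a|^{1/2}\Big/\sum_b|\mu_b|^{1/2}.$$
This mapping preserves the vanishing of coordinates. So linear homotopies show that
$\lambda:(A,\partial A)\to(\Delta,\partial\Delta)$ is a homotopy equivalence. We
denote stable homotopy, regarded as a homology theory, by $\pi^s_*$.

\begin{lem}
\label{padic}
If a prime $p$ divides $r$, then the image of
$$\pi^s_{M-1}(Y,\partial Y)\to\pi^s_{M-1}(A,\partial A)\cong\Z$$
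contains a power of $p$.
\end{lem}

The reason is that the deleted hyperplanes disappear modulo $p$. The idea of
removing a topological obstruction by reducing a variety modulo two primes is due
to Deligne and Sullivan \cite{ds}, who applied it to flat bundles. In Tverberg-type
problems, different primes were played against each other by \"Ozaydin \cite{oz}.

\begin{pf}
Choose a valuation ring $\mathcal O$ with fraction field $\C$ whose maximal ideal
contains $p$. Its residue field $\kappa$ is algebraically closed of characteristic
$p$. Let $\ell\neq p$ be a prime; it is invertible in $\mathcal O$. We use three
theorems on \'etale cohomology with coefficients $\F_\ell$ \cite{sga}.
\begin{itemize}
\item Higher direct images under a quasi-compact, quasi-separated morphism of
schemes on which $\ell$ is invertible commute with smooth base change (Expos\'e
XVI).
\item The \'etale cohomology of a smooth complex variety is the cohomology of its
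space of complex points (Expos\'e XI).
\item An affine space over $\kappa$ has the cohomology of a point (Expos\'e XV).
\end{itemize}

Let $j:\Spec\C\to\Spec\mathcal O$ be the generic point. Every local ring of
$\mathcal O$ is integrally closed in $\C$, hence strictly henselian. So every
stalk of $Rj_*\F_\ell$ is the cohomology of $\Spec\C$, that is,
$Rj_*\F_\ell=\F_\ell$. By the first two theorems, every smooth $\mathcal O$-scheme
$\mathcal X$ of finite type satisfies
\begin{equation}
\label{comp}
H^*(\mathcal X;\F_\ell)\cong H^*(\mathcal X_{\C};\F_\ell)\cong
H^*(\mathcal X(\C);\F_\ell).
\end{equation}

Let $\mathcal A=\Spec\mathcal O[\mu_1,\dots,\mu_M]/(\mu([M])-1)$, and let
$\mathcal Y\subset\mathcal A$ be the open subscheme on which
$\prod_I(1-r\mu(I))$ is invertible. This product is equal to $1$ over $\kappa$, so
$\mathcal Y$ contains the whole special fiber $\mathcal A_\kappa$. We obtain a
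commutative diagram of topoi, with the classical topology in the upper row and the
\'etale topology in the lower one:
$$\begin{array}{ccccc}
 & & Y&\longrightarrow&A\\
 & &\downarrow& &\downarrow\\
\mathcal A_\kappa&\longrightarrow&\mathcal Y&\longrightarrow&\mathcal A .
\end{array}$$
By (\ref{comp}) the two vertical arrows induce isomorphisms in
$\F_\ell$-cohomology. So does the composite $\mathcal A_\kappa\to\mathcal A$, since
both schemes are acyclic. The same three statements hold after any set of
coordinates is put equal to zero. By the Mayer--Vietoris sequence for closed
covers, they also hold for the closed subsets $\mu_1\cdots\mu_M=0$, which we again
denote by $\partial$.

Now let $E$ be a spectrum with finitely many nonzero homotopy groups, all of them
finite $\ell$-groups. The $E$-cohomology of a topos is defined by the
hypercohomology spectrum of the constant sheaf $E$ (see \cite[\S1]{tho},
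\cite{j}). This spectrum is functorial in the topos and exact in $E$. It gives
sheaf cohomology for Eilenberg--Mac\,Lane spectra, and the usual $E$-cohomology for
polyhedra. Our $E$ is obtained from shifts of $H\F_\ell$ by finitely many
extensions. Hence the three arrows above induce isomorphisms in $E$-cohomology, both
absolute and relative to $\partial$. In particular the composite
$$E^*(\mathcal A,\partial\mathcal A)\to E^*(\mathcal Y,\partial\mathcal Y)\to
E^*(\mathcal A_\kappa,\partial\mathcal A_\kappa)$$
is an isomorphism, and therefore
\begin{equation}
\label{inj}
E^*(A,\partial A)\to E^*(Y,\partial Y)\quad\mbox{is injective.}
\end{equation}

The semialgebraic pair $(Y,\partial Y)$ has the homotopy type of a finite CW pair.
Consider the cofiber sequence of finite spectra
$$\Sigma^\infty(Y/\partial Y)\longrightarrow\Sigma^\infty(A/\partial A)\simeq
S^{M-1}\stackrel{\iota}{\longrightarrow}C .$$
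The lemma says that the order of $\iota$ in the finitely generated group
$\pi_{M-1}C$ is a power of $p$. If it is not, then $\iota\notin\ell^h\pi_{M-1}C$
for some prime $\ell\neq p$ and some $h$. Let $E$ be the Postnikov truncation in
degrees $\leq M-1$ of the cofiber of $\ell^h:C\to C$. It is a spectrum of the kind
considered above, and $\pi_{M-1}C/\ell^h$ injects into $\pi_{M-1}E$. So
$S^{M-1}\to C\to E$ is a nonzero element of $E^0(A,\partial A)$ which vanishes on
$(Y,\partial Y)$. This contradicts (\ref{inj}).
\end{pf}

Next we pass from measures to configurations of vectors. Put
$$U_r=\{X\in(\R^n)^{rn-2}:\nu(X)<r\}.$$
This set is open and invariant under $GL_n(\R)$. Let
$\delta_r:\R^n\setminus\{0\}\to U_r$ be the diagonal mapping
$v\mapsto(v,\dots,v)$.

\begin{lem}
\label{order}
If $n\geq3$ and a prime $p$ divides $r$, then the stable homotopy class of
$\delta_r:S^{n-1}\to U_r$ is annihilated by a power of $p$.
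\end{lem}

\begin{pf}
Let $M=n-1$, let $e_1,\dots,e_M$ be the standard basis of $\R^M$, and identify
$\R^n$ with $\{x\in\R^M:\sum x_a=0\}\oplus\C$. Put $\epsilon_1=r-1$ and
$\epsilon_2=\dots=\epsilon_r=-1$. Given $\lambda\in\R^M$ with $\sum\lambda_a=1$,
$\phi\in\C^M$, $w\in\C$ and real numbers $T\geq0$, $\Lambda>0$, consider the
configuration $X$ of the following $rM+r-2=rn-2$ vectors:
$$\begin{array}{lll}
(e_a-\lambda,\ w+\epsilon_i\phi_a), & a\in[M],\ i\in[r] & \mbox{(ordinary vectors),}\\[2pt]
(e_1-\lambda,\ w+\Lambda w+hT), & h\in[r-2] & \mbox{(additional vectors).}
\end{array}$$
The vectors with first component $e_a-\lambda$ form the $a$-th {\em group}. The
groups serve to force equal coefficients, a condition studied in \cite{so}. Put
$c=r\sum_a|\phi_a|$.

\smallskip
{\em Step 1. If $\nu(X)\geq r$, then $\lambda\in\Delta$ and
$|w|\leq r(c+T)/\Lambda$.}
Take $r$ vanishing convex combinations with disjoint supports, and call them the
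parts. The first component shows that each part gives the total weight $\lambda_a$
to the $a$-th group. So $\lambda\in\Delta$. Moreover, if $a\geq2$ and
$\lambda_a>0$, then each part uses exactly one of the $r$ vectors of the $a$-th
group. The second component of the $j$-th part gives
\begin{equation}
\label{part}
w+z_j+\beta_j+\sum_hs_{jh}(\Lambda w+hT)=0 .
\end{equation}
Here $z_j=\sum_{a\geq2}\epsilon_{ja}\lambda_a\phi_a$ with
$\epsilon_{ja}\in\{r-1,-1\}$. The number $\beta_j$ is the contribution of the terms
$\epsilon_i\phi_1$, and $s_{jh}$ are the weights of the additional vectors. We have
$$\sum_jz_j=0,\qquad|z_j|\leq c,\qquad|\beta_j|\leq\lambda_1c .$$

Let $s=\sum_{j,h}s_{jh}$. We claim that $|\sum_j\beta_j|\leq rcs$. If some part
uses no ordinary vector of the first group, then $s\geq\lambda_1$ and the claim is
clear. Otherwise each part uses exactly one such vector, with the weight
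$\lambda_1-\sum_hs_{jh}$, and the claim follows from $\sum\epsilon_i=0$. Adding
the equations (\ref{part}) we now get $(r+\Lambda s)|w|\leq r(c+T)s$, which proves
Step 1.

\smallskip
For $\mu\in Y$ we choose the parameters
$$\lambda=\lambda(\mu),\qquad\phi_a=\frac{\mu_a}{\lambda_a},\qquad
T=\frac{12c^2}{\theta},\qquad\Lambda=\frac{3r(c+T)}{\theta},$$
where $\phi_a=0$ if $\mu_a=0$, and $\theta=\min_I|r\mu(I)-1|\in(0,1]$. All of them
are continuous in $\mu$. Denote the resulting configuration by $X(\mu,w)$.

\smallskip
{\em Step 2. $X(\mu,w)\in U_r$ for all $\mu\in Y$ and $w\in\C$.}
Suppose not. Then $|w|\leq\theta/3$ by Step 1. It suffices to find a part $j$ which
uses no additional vector and satisfies $|\beta_j-\epsilon\mu_1|\leq\theta/3$ for
some $\epsilon\in\{r-1,-1\}$. Indeed, (\ref{part}) then gives
$|z_j+\epsilon\mu_1|\leq2\theta/3$. But $z_j+\epsilon\mu_1=r\mu(I)-1$ for some $I$,
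and this contradicts the definition of $\theta$.

If $\lambda_1\leq2c/T$, take any part without additional vectors; it exists since
there are only $r-2$ of them. For this part
$|\beta_j+\mu_1|\leq2\lambda_1c\leq\theta/3$.

Now let $\lambda_1>2c/T$. The first group has $2r-2$ vectors and every part uses at
least one of them. So two parts $j\neq j'$ use exactly one each. If both of these
vectors were additional, subtracting the two equations (\ref{part}) would give
$\lambda_1T\leq|z_j-z_{j'}|\leq2c$. Hence one of them is ordinary, and its part has
$\beta_j=\epsilon\mu_1$. This proves Step 2.

\smallskip
Let $\mathbb D\subset\C$ be the closed unit disc and $o$ the barycenter of
$\Delta$. Put $Q=(\partial Y\times\mathbb D)\cup(Y\times\partial\mathbb D)$ and
$H(\mu,w)=(o-\lambda(\mu),w)\in\R^n$.

\smallskip
{\em Step 3. The mappings $X$ and $\delta_r\circ H$ from $Q$ to $U_r$ are
homotopic.}
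First replace $\lambda$ by $\lambda+t(\lambda-o)$, $0\leq t\leq1$, keeping the
other parameters fixed. Then shrink $\phi$ and $T$ linearly to zero. By Steps 1 and
2 we stay in $U_r$: if $\mu\in\partial Y$, then $\lambda$ leaves $\Delta$ as soon
as $t>0$, and if $|w|=1$, then the inequality of Step 1 fails throughout. After
this, all the vectors lie in an open halfspace which also contains $H(\mu,w)$.
Namely, if $\mu_a=0$, then their $a$-th coordinates are positive, and if $|w|=1$,
then their second components are positive multiples of $w$. So we finish by moving
them linearly to $H(\mu,w)$.

\smallskip
By Lemma \ref{padic} there is $\zeta\in\pi^s_{n-2}(Y,\partial Y)$ whose degree is a
power $p^b$. Let $\zeta'\in\pi^s_{n-1}(Q)$ be the boundary of
$\zeta\times[\mathbb D]\in\pi^s_n(Y\times\mathbb D,Q)$. Then
$H_*\zeta'=\pm p^b[S^{n-1}]$ in $\pi^s_{n-1}(\R^n\setminus\{0\})$. On the other
hand $X_*\zeta'=0$, since by Step 2 the mapping $X$ extends to $Y\times\mathbb D$.
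Step 3 now gives $p^b(\delta_r)_*[S^{n-1}]=0$.
\end{pf}

This already gives a counterexample in which the projections of points are replaced
by arbitrary sections of $\xi$.

\begin{lem}
\label{sections}
Under the assumptions of Theorem \ref{lower}, for some $q\geq3$ there are a
sequence $X$ of $rn-2$ sections, a sequence $X'$ of $r'n-2$ sections, and sections
$x_3,\dots,x_q$ of $\xi$ over $\Gr_{n+q,n}$, all continuous, such that at every
point
\begin{equation}
\label{bad}
\nu(X)<r,\quad\mbox{or}\quad\nu(X')<r',\quad\mbox{or}\quad(x_3,\dots,x_q)\neq0 .
\end{equation}
\end{lem}

\begin{pf}
Let $\mathcal W$ be the set of all sequences $(X,X',x)$ of vectors in $\R^n$,
$x=(x_3,\dots,x_q)$, which satisfy (\ref{bad}). It is open and
$GL_n(\R)$-invariant. Repeating the first two vectors gives an equivariant mapping
$\delta:(\R^n)^q\setminus\{0\}\to\mathcal W$. Its restriction to the sphere
$S^{n-1}*S^{n-1}*S^{n(q-2)-1}$ is the composite of
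$\delta_r*\delta_{r'}*\mathrm{id}$ and the mapping
$$U_r*U_{r'}*S^{n(q-2)-1}\to\mathcal W,\qquad
t_1X\oplus t_2X'\oplus t_3x\mapsto(t_1X,t_2X',t_3x).$$
The stable class of $\delta_r*\delta_{r'}$ is the suspended smash product of the
stable classes of $\delta_r$ and $\delta_{r'}$. By Lemma \ref{order} it is
annihilated by an integer $e$, where $e=1$ in case (A), and $e$ is a power of the
odd prime $p$ in case (B). The join with a sphere is an iterated suspension, so
$e[\delta]=0$ in $\pi_{nq-1}(\mathcal W)$ for large $q$. Fix such a $q$ and put
$\Gamma=\Gr_{n+q,n}$, a manifold of dimension $nq$.

There is a section $s$ of $\xi^{\oplus q}$ whose zeros lie in the interior of a
closed ball in $\Gamma$ and have total index $\pm e$. For $e=1$ take the section
(\ref{sec}). In case (B) we have $w_1(T\Gamma)=(n+q)w_1(\xi)$ with $n$ odd, so
$$w_1(T\Gamma)+w_1(\xi^{\oplus q})=w_1(\xi)\neq0 .$$
Hence the index of a zero changes sign when it is carried around a suitable loop.
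By creating two zeros of opposite signs and carrying one of them around this loop,
we can change the total index by $2$ or by $-2$. So every odd value occurs.

Outside the ball we take the sections $\delta\circ s$. Over the ball we trivialize
$\xi$. On its boundary $\delta\circ s$ represents $\pm e[\delta]=0$, so it extends
to a mapping of the ball into $\mathcal W$.
\end{pf}

It remains to imitate arbitrary sections by finite sets of points. For $n+2$ points
of an $n$-dimensional space put
$$\mathrm{Rad}(a_1,\dots,a_{n+2})=\bigcap_{j=1}^{n+2}\conv\{a_i:i\neq j\}.$$
If the points affinely span the space, then this set consists of their unique Radon
point. Indeed, the Radon point clearly belongs to it. Conversely, the convex
representations of a point of this set form a segment on which every coefficient
vanishes somewhere, and hence at an endpoint. So the two endpoints have disjoint
supports.

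Let $V=\R^{n+q}$ and $\Gamma=\Gr_{n+q,n}$. A {\em program} with $m$ steps consists
of the space $V'=V\oplus\R g_1\oplus\dots\oplus\R g_m$ and of vectors
$$a_{t,1},\dots,a_{t,n+2}\in V\oplus\R g_1\oplus\dots\oplus\R g_{t-1},
\qquad t\in[m].$$
A {\em run} of the program at $L\in\Gamma$ is a linear mapping $\alpha:V'\to L$
which extends $\pi_L$ and satisfies
\begin{equation}
\label{run}
\alpha(g_t)\in\mathrm{Rad}\big(\alpha(a_{t,1}),\dots,\alpha(a_{t,n+2})\big),
\qquad t\in[m].
\end{equation}
Finitely many programs can be joined into one by listing their steps one after
another.

\begin{lem}
\label{approx}
For every continuous section $s$ of $\xi$ over $\Gamma$ and every $\varepsilon>0$
there are a program and a vector $v\in V'$ such that
$|\alpha(v)-s(L)|<\varepsilon$ for every run $\alpha$ at every $L\in\Gamma$.
\end{lem}

\begin{pf}
Given $v_1,\dots,v_n\in V$, call the open set of those $L$ in which
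$\pi_Lv_1,\dots,\pi_Lv_n$ form a basis a {\em chart}. We first let $L$ range only
over a compact subset $Z$ of a chart, and use this basis to identify every $L$ with
$\R^n$.

Call a continuous function $f:Z\to\R^n$ {\em exact} if, for some program and some
$v\in V'$, every run at every $L\in Z$ has $\alpha(v)=f(L)$. The exact functions
form a vector space. It contains the constants, and also the functions
$L\mapsto\pi_Lv$, $v\in V$, which separate the points of $Z$.

Let $f$ be exact, let $h$ be a linear functional on $\R^n$, and let $h(u)=1$. For
large $R$, the Radon point of $f+Ru$, $f-Ru$ and the $n$ vertices of a large simplex
around the origin of $\ker h$ is $f-h(f)u$. So $h(f)u$ is exact. The mappings
$x\mapsto h(x)u$ with $h(u)=1$ span all endomorphisms of $\R^n$. Hence the exact
functions are precisely those whose coordinates lie in a certain vector space
$\mathcal F$ of real functions.

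If $\psi\in\mathcal F$ and $R>\max|\psi|$, then the Radon point of
$\psi e_1,\,0,\,Re_1,\,e_2,\dots,e_n$ is $\max(\psi,0)e_1$. So $\mathcal F$ is a
vector lattice which contains the constants and separates points. By the
Stone--Weierstrass theorem it is dense in $C(Z)$. This proves the assertion over
$Z$.

We glue these approximations by the interpolation argument of Baker and Pixley
\cite{bp}. Any $n+1$ points of $\Gamma$ lie in a common chart. By Lebesgue's
covering lemma applied to $\Gamma^{n+1}$, there is a finite cover of $\Gamma$ by
compact sets, any $n+1$ of which lie in a common chart. We prove the assertion over
the union of any $j$ of these sets by induction on $j$. It is known for
$j\leq n+1$.

Given $j\geq n+2$ sets, select $n+2$ of them. For the $i$-th selected set, take a
program and a vector $a_i$ which work over the union of the other $j-1$ sets. Join
these programs and add a last step $g$ with the vectors $a_1,\dots,a_{n+2}$. In any
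run at a point $L$ of the union, all the $\alpha(a_i)$ except at most one lie in
the open $\varepsilon$-ball around $s(L)$. By (\ref{run}), so does $\alpha(g)$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{lower}]
Take the sections of Lemma \ref{sections}. By compactness there is $\varepsilon>0$
such that (\ref{bad}) remains true in every fiber when each vector is moved by less
than $\varepsilon$. By Lemma \ref{approx} there is one program, with $m$ steps, in
which each of these sections is approximated within $\varepsilon$ by a vector of
$V'$. Put $k=q+m$, so that $V'=\R^{n+k}$. We take the following $k+1$ multisets in
$V'$:
\begin{itemize}
\item $S_0$ and $S_1$ consist of the vectors approximating $X$ and $X'$;
\item for $3\leq i\leq q$, the vector approximating $x_i$, repeated
$(\rho-1)(n+2)$ times;
\item for $t\in[m]$, the points $a_{t,j}-g_t$, $j\in[n+2]$, each repeated $\rho-1$
times;
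\item the origin, repeated $(\rho-1)(n+2)$ times.
\end{itemize}

Suppose that a $k$-flat $F$ is an $r$-transversal of $S_0$, an $r'$-transversal of
$S_1$ and a $\rho$-transversal of all the others. It contains the origin, so we have
the quotient mapping $\alpha:V'\to V'/F$ onto an $n$-dimensional space. For all $t$
and $j$, one of the $\rho$ parts of the multiset belonging to step $t$ misses the
$\rho-1$ copies of $a_{t,j}-g_t$. This gives
$\alpha(g_t)\in\conv\{\alpha(a_{t,i}):i\neq j\}$, which is (\ref{run}).

By induction on $t$, all $\alpha(g_t)$ lie in $\alpha(V)$, so $\alpha(V)=V'/F$. Let
$L\in\Gamma$ be the orthogonal complement of $F\cap V$ in $V$. When $V'/F$ is
identified with $L$, the mapping $\alpha$ becomes a run at $L$. But
$\nu(\alpha S_0)\geq r$, $\nu(\alpha S_1)\geq r'$, and $\alpha$ vanishes on the
vectors approximating $x_3,\dots,x_q$. This contradicts the choice of
$\varepsilon$.

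Finally, the flats meeting a compact set form a compact family. So the existence of
a common transversal is a closed condition on the points, and after a small
perturbation we may assume that all the points are distinct.
\end{pf}

\begin{rem}
{\rm The powers of $2$, and in particular the case treated in \cite{v}, are
exceptional. Suppose that $r_i=2$ and $|S_i|=n+2$ for all $i\geq1$, where $n\geq4$
and $k$ is arbitrary. If $r_0=r$ is a power of $2$, then $(r-1)(n+1)+1$ points
suffice for $S_0$. For every other $r$, Theorems \ref{upper} and \ref{lower} show
that the least sufficient number lies between $rn-1$ and $rn+r-1$.}
\end{rem}

\begin{rem}
{\rm We have not determined which of the four values $n-4,\dots,n-1$ is taken by
$e(n)$. Our construction also gives no explicit bound on $k$, so it says nothing
about transversal lines, for example.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{sga} M. Artin, A. Grothendieck, J.-L. Verdier, {\em Th\'eorie des topos et
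cohomologie \'etale des sch\'emas (SGA 4), Tome 3}, Lecture Notes in Math. 305,
Springer, 1973.

\bibitem{ak} S. Avvakumov, R. Karasev, The affine Tverberg theorem revisited,
arXiv:2609.12483.

\bibitem{bp} K. A. Baker, A. F. Pixley, Polynomial interpolation and the Chinese
remainder theorem for algebraic systems, {\em Math. Z.} 143 (1975), 165--174.

\bibitem{bs} I. B\'ar\'any, P. Sober\'on, Tverberg's theorem is 50 years old: a
survey, {\em Bull. Amer. Math. Soc.} 55 (2018), 459--492.

\bibitem{bmz} P. V. M. Blagojevi\'c, B. Matschke, G. M. Ziegler, Optimal bounds for
a colorful Tverberg--Vre\'cica type problem, {\em Adv. Math.} 226 (2011),
5198--5215.

\bibitem{ds} P. Deligne, D. Sullivan, Fibr\'es vectoriels complexes \`a groupe
structural discret, {\em C. R. Acad. Sci. Paris} 281 (1975), 1081--1083.

\bibitem{do} V. L. Dol'nikov, A generalization of the ham sandwich theorem,
{\em Math. Notes} 52 (1992), 771--779.

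\bibitem{f} F. Frick, Counterexamples to the topological Tverberg conjecture,
{\em Oberwolfach Rep.} 12 (2015), 318--321.

\bibitem{j} J. F. Jardine, {\em Generalized \'Etale Cohomology Theories}, Progress
in Math. 146, Birkh\"auser, 1997.

\bibitem{k} R. N. Karasev, Tverberg's transversal conjecture and analogues of
nonembeddability theorems for transversals, {\em Discrete Comput. Geom.} 38 (2007),
513--525.

\bibitem{mw} I. Mabillard, U. Wagner, Eliminating Tverberg points, I. An analogue of
the Whitney trick, {\em Proc. 30th Symp. Comput. Geom.} (2014), 171--180.

\bibitem{oz} M. \"Ozaydin, Equivariant maps for the symmetric group, preprint,
University of Wisconsin--Madison, 1987.

\bibitem{ss} N. Sadovek, P. Sober\'on, Complex analogues of the Tverberg--Vre\'cica
conjecture and central transversal theorems, arXiv:2408.14337.

\bibitem{sa} K. S. Sarkaria, Tverberg's theorem via number fields, {\em Israel J.
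Math.} 79 (1992), 317--320.

\bibitem{so} P. Sober\'on, Equal coefficients and tolerance in coloured Tverberg
partitions, {\em Combinatorica} 35 (2015), 235--252.

\bibitem{th} R. Thom, Quelques propri\'et\'es globales des vari\'et\'es
diff\'erentiables, {\em Comment. Math. Helv.} 28 (1954), 17--86.

\bibitem{tho} R. W. Thomason, Algebraic $K$-theory and \'etale cohomology,
{\em Ann. Sci. \'Ecole Norm. Sup.} 18 (1985), 437--552.

\bibitem{t} H. Tverberg, A generalization of Radon's theorem, {\em J. London Math.
Soc.} 41 (1966), 123--128.

\bibitem{tv} H. Tverberg, S. Vre\'cica, On generalizations of Radon's theorem and
the ham sandwich theorem, {\em European J. Combin.} 14 (1993), 259--264.

\bibitem{v} S. T. Vre\'cica, On Tverberg's conjecture, arXiv:math/0207011;
{\em Discrete Comput. Geom.} 29 (2003), 505--510.

\bibitem{z} R. T. \v Zivaljevi\'c, The Tverberg--Vre\'cica problem and the
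combinatorial geometry on vector bundles, {\em Israel J. Math.} 111 (1999), 53--76.

\bibitem{zv} R. T. \v Zivaljevi\'c, S. T. Vre\'cica, An extension of the ham
sandwich theorem, {\em Bull. London Math. Soc.} 22 (1990), 183--186.

\end{thebibliography}

\end{document}
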